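\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Unforced instability of Prandtl boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth shear boundary layer which is spectrally unstable for the Euler equations is nonlinearly unstable in $L^\infty$, at order one, for the Navier-Stokes equations with the no-slip condition in the limit $\nu\to0$. No force is added, and the profile need not be analytic. The initial perturbation may be as small as $e^{-c/\sqrt\nu}$ in every Sobolev space. In particular, the first case of the alternative of Grenier and Nguyen between the Prandtl layer and its sublayer always occurs. We also prove that the spectral assumption holds for every profile which is not monotonic. In three dimensions, the instability extends to every profile which is not unidirectional.
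\end{abstract}

\section{Introduction}

We study the vanishing viscosity limit of the incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu^\nu+(u^\nu\cdot\nabla)u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu_{|y=0}=0,
\end{equation}
on $\Omega=\TT\times\RR_+$, where $\TT=\RR/L\ZZ$ and $L>0$ is fixed. Prandtl's theory predicts that
\begin{equation}\label{Ansatz}
u^\nu(t,x,y)=u^E(t,x,y)+u^P\Big(t,x,\frac y{\sqrt\nu}\Big)+o(1)_{L^\infty},
\end{equation}
where $u^E$ solves the Euler equations and $u^P$ is a boundary layer corrector. This has been justified for analytic data \cite{SC,NN}, for vorticity supported away from the wall \cite{Mae}, and for Gevrey perturbations of monotonic and concave layers \cite{GMM}.

In Sobolev spaces, the basic test of \eqref{Ansatz} is the stability of the exact solution
$$
U^\nu(t,y)=\begin{pmatrix}U_s(t,y/\sqrt\nu)\\0\end{pmatrix},\qquad
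\partial_tU_s=\partial_z^2U_s,\quad U_s(t,0)=0,\quad U_s(0,z)=U(z).
$$
Starting from a profile $U$ which is unstable for the Euler equations, Grenier \cite{G} proved that perturbations of size $\nu^N$ can reach the size $\nu^{1/4}$. The argument stops there, because the growing wave creates a viscous sublayer of thickness $\nu^{3/4}$ with large gradients. Grenier and Nguyen \cite{GN1} then obtained an alternative: either the Prandtl layer or this sublayer is unstable at order one in $L^\infty$. In \cite{GN2} they proved that the Prandtl layer itself is unstable at order one, provided that $U$ is analytic, that the unstable eigenvalue is simple, and that a force of size $\nu^N$ is added to \eqref{NS}. For profiles which are only $C^\infty$, Bian and Grenier \cite{BG} reach the size $\nu^\theta$ for any $\theta>0$, again with a force. We refer to \cite{Pad,QR} for Navier boundary conditions.

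The purpose of this paper is to reach order one with no force, no analyticity and no condition on the multiplicity.

\bigskip
\noindent{\bf Assumption on $U$.}
\medskip

\noindent Throughout, $U$ and all its derivatives are bounded on $[0,\infty)$, $U(0)=0$, and $U$ has a finite limit $U_\infty$ at infinity. No decay rate and no compatibility condition are required. An unstable mode is a nonzero solution $\psi\in H^2\cap H^1_0(\RR_+)$ of the Rayleigh equation
\begin{equation}\label{Ray}
(U-c)(\partial_z^2-\alpha^2)\psi=U''\psi,\qquad \alpha>0,\quad\Im c>0 .
\end{equation}
Let $\lambda_*$ be the supremum of the growth rates $\alpha\Im c$ of these modes, with $\lambda_*=0$ if there is none. The energy estimate gives $\lambda_*\le\frac12\|U'\|_{L^\infty}$. We call $U$ \emph{spectrally unstable} if $\lambda_*>0$.

\begin{theorem}\label{main}
Let $U$ be spectrally unstable and let $0<r<\lambda_*$. There are positive constants $\sigma_0,t_0,\nu_0,R$ and $C_s$, $s=0,1,2,\dots$, with the following property. For every $0<\nu\le\nu_0$ and every $T\in[\sqrt\nu/t_0,t_0]$, there is a solution $u^\nu$ of \eqref{NS} with smooth initial data such that
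\begin{equation}\label{small}
\|u^\nu(0)-U^\nu(0)\|_{H^s}\le C_s\,\nu^{-3s/4}e^{-rT/\sqrt\nu}\qquad\text{for all }s,
\end{equation}
while the normal component of the velocity satisfies
\begin{equation}\label{large}
\|u_2^\nu(T)\|_{L^p(\TT\times(0,R\sqrt\nu))}\ge\sigma_0\,\nu^{1/(2p)}\qquad\text{for all }1\le p\le\infty .
\end{equation}
In particular $\|u^\nu(T)-U^\nu(T)\|_{L^\infty}\ge\sigma_0$. Moreover, for $0\le t\le T$,
\begin{equation}\label{upper}
\|u^\nu(t)-U^\nu(t)\|_{L^\infty}\le C_0e^{-r(T-t)/(2\sqrt\nu)}.
\end{equation}
\end{theorem}

The choice $T=r^{-1}(N+s+1)\sqrt\nu\log\nu^{-1}$ gives, for small $\nu$, a perturbation smaller than $\nu^N$ in $H^s$. Thus the first case of the alternative in \cite{GN1} always holds, with $\sigma_0$ independent of $N$ and $s$. The choice $T=t_0$ gives a perturbation of size $e^{-c/\sqrt\nu}$. The exponent $T/\sqrt\nu$ in \eqref{small} has the optimal order, since the energy estimate yields
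$$
\|u^\nu(T)-U^\nu(T)\|_{L^2}\le e^{\|U'\|_{L^\infty}T/(2\sqrt\nu)}\|u^\nu(0)-U^\nu(0)\|_{L^2}.
$$
The estimate \eqref{large} says that the normal velocity is of order one on a fixed proportion of the Prandtl layer, where Prandtl's theory predicts $O(\sqrt\nu)$.

Our second result removes the spectral assumption outside the class of monotonic profiles.

\begin{theorem}\label{nonmon}
If $U'(z_0)=0$ and $U(z_0)\ne U_\infty$ for some $z_0\ge0$, then $U$ is spectrally unstable. In particular, Theorem \ref{main} applies to every profile which is not monotonic.
\end{theorem}

\begin{corollary}\label{threeD}
Consider \eqref{NS} on $\TT^2\times\RR_+$, and a tangential profile $\mathbf U:\RR_+\to\RR^2$ whose components satisfy the standing assumption. Then \eqref{small} and \eqref{large}, for the normal velocity, hold with some $r>0$, except possibly when $\mathbf U=U\mathbf e$ with $\mathbf e$ a fixed vector and $U$ monotonic and not spectrally unstable.
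\end{corollary}

Long unstable waves travelling near an extremum of the velocity are classical for jets \cite{DH}. Theorem \ref{nonmon} needs neither symmetry nor non-degeneracy of the critical point. Related conditions appear in the ill-posedness results \cite{GD,LWY} for the Prandtl equations.

We do not treat layers which depend on $x$, nor monotonic profiles with $\lambda_*=0$. For the latter, only instabilities of vanishing amplitude are known \cite{GN3,BG}, and order one remains open.

Let us describe the method. The sublayer is destabilized by short waves, so we want a solution which is analytic in $x$. When $U$ is not analytic, this cannot be expected in Eulerian variables. We therefore replace $y$ by a label $Y$ which is transported by the Navier-Stokes flow itself. In the variables $(x,Y)$ there is no vertical transport, and the profile is never composed with an unknown. Analyticity in $x$ alone can then be propagated. We obtain an exact solution from one fixed point argument, prescribing its unstable component at the final time.

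Several ingredients come from earlier work. Such semi-Lagrangian labels are used for hydrostatic flows \cite{Br}. That Lagrangian variables preserve directional analyticity for the Euler equations, while Eulerian ones do not, is due to Constantin, Kukavica and Vicol \cite{CKV}. Lin and Zeng \cite{LZ} built unstable manifolds for the Euler equations by the Lyapunov-Perron method in Lagrangian variables. We express the no-slip condition through the vorticity in the spirit of \cite{And,Mae,NN}. The idea of building an exact solution with exponentially small harmonics, which leaves the sublayer instabilities unexcited, is that of \cite{GN2}.

\section{Setting of the construction}

In Sections 2--4 we fix $U$ and $r$ as in Theorem \ref{main}. Constants in $\lesssim$ and $\approx$ are independent of $\nu$, $T$ and the Fourier frequencies, once $\nu_0$ and $t_0$ are small enough. We write $\br k=1+|k|$.

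\subsection{A first scaling}

Choose a mode \eqref{Ray}, with wave number $\alpha_0$, whose growth rate exceeds $\max(r,2\lambda_*/3)$. Let $n$ be the integer nearest to $\alpha_0L/(2\pi\sqrt\nu)$, and let $\ell=L/(2\pi n)$. Then $\theta=\alpha_0\ell/\sqrt\nu$ tends to $1$ as $\nu\to0$. We divide $t,x,y$ by $\ell$, keep their names, and look for solutions which are $2\pi$-periodic in the new $x$. The viscosity and the final time become
$$
\eps=\nu/\ell\approx\sqrt\nu,\qquad\tau=T/\ell,\qquad\text{with}\quad\tau\ge1,\quad\eps\tau\lesssim t_0 .
$$
The shear flow becomes $(V(t,y),0)$, where $V_t=\eps V''$, $V(t,0)=0$, and
$$
V(0,y)=U_0(\theta y),\qquad U_0(y):=U(y/\alpha_0).
$$
Primes denote derivatives in the normal variable.

The odd extension of $V(0,\cdot)$ lies in $W^{2,\infty}(\RR)$, and its third derivative is a bounded function plus a multiple of the Dirac mass. Hence
\begin{equation}\label{V}
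|V|\lesssim\min(y,1),\qquad|V'|+|V''|\lesssim1,\qquad\|V'''(t)\|_{L^\infty+(\eps t)^{-1/4}L^2}\lesssim1 .
\end{equation}
The last bound means that $V'''$ is the sum of a bounded function and a function of $L^2$ norm $O((\eps t)^{-1/4})$.

By interpolation, $U_0''$ tends to zero at infinity. As $\nu+t_0\to0$, we therefore have $V\to U_0$ uniformly, and $V''\to U_0''$ uniformly on $y\ge\eta$ for each $\eta>0$. For $k\ge1$ let $\Delta_k=\partial_y^2-k^2$, with the Dirichlet condition. Its inverse maps $L^1$ and $L^2$ into $L^2$, uniformly in $k$. It follows that
\begin{equation}\label{kappa}
\kappa:=\sup_{t\le\tau,\ k\ge1}\Big(\|V-U_0\|_{L^\infty}+\|\Delta_k^{-1}(V''-U_0'')\|_{L^2\to L^2}\Big)\longrightarrow0
\end{equation}
as $\nu+t_0\to0$.

\subsection{Linear instability}

For $k\ge1$, consider the bounded operators on $L^2(\RR_+)$
$$
L_kh=-ik\big(U_0h-\Delta_k^{-1}(U_0''h)\big),\qquad L_k(t)h=-ik\big(Vh-\Delta_k^{-1}(V''h)\big).
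$$
The operator $L_k$ is a compact perturbation of $-ikU_0$. Off the imaginary axis, its spectrum thus consists of isolated eigenvalues of finite multiplicity. The equation $L_kh=-ikch$ is the Rayleigh equation for the profile $U_0$ and the stream function $(c-U_0)h$. So the spectrum of $L_k$ lies in $\{\Re\lambda\le\lambda_*/\alpha_0\}$. By the choice of $\alpha_0$, there are $\lambda$, $h_*\neq0$ and $\beta$ such that
$$
L_1h_*=\lambda h_*,\qquad\Re\lambda>\beta,\qquad\alpha_0\beta>\max(r,2\lambda_*/3),
$$
and such that $L_1$ has no spectrum with real part $\beta$. We set $\chi_*=-\Delta_1^{-1}(U_0''h_*)=(i\lambda-U_0)h_*$, which is not zero.

Let $P$ be the spectral projection of $L_1$ on $\{\Re>\beta\}$. It has finite rank. If $\Re\mu>0$ and $(L_1-\mu)h=h^\circ$, then $(iU_0+\mu)h=i\Delta_1^{-1}(U_0''h)-h^\circ$. By induction, the functions in the range of $P$ belong to every $H^s$ and vanish at $0$.

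To the frequency $k\in\ZZ$ we attach the rate
$$
\beta_k=\beta\br k/2 .
$$
Then $\beta_1=\beta$, $\beta_k>\lambda_*/\alpha_0$ for $k\ge2$, and $\beta_{j+l}\le\beta_j+\beta_l$. For a function of frequency $k$ with values in a space $Z$, we write
$$
|f|_{p,Z}=\big\|e^{\beta_k(\tau-t)}f\big\|_{L^p(0,\tau;Z)} .
$$
We omit $Z$ when it is $L^2(\RR_+)$ or $\mathbb C$. Given an amplitude $a\geq0$, we shall impose
\begin{equation}\label{time}
(1-P)h(0)=0,\quad Ph(\tau)=ah_*\quad\text{if }k=1,\qquad\quad h(0)=0\quad\text{if }k\ge2 .
\end{equation}
Set $a_1=a$, and $a_k=0$ otherwise.

\begin{lemma}\label{dich}
For $k\ge1$, the equation $h_t=L_k(t)h+S$ with the conditions \eqref{time} has a unique solution, and
$$
k^{1/2}|h|_\infty+k|h|_2+|h_t|_2\lesssim|S|_2+a_k .
$$
If $k=1$, then also $\|h(\tau)-ah_*\|_{L^2}\lesssim|S|_2+\kappa a$.
\end{lemma}

\begin{proof}
We have $\Re\br{L_k(t)h,h}\le Ck^{-1}\|h\|^2$. The energy estimate for $e^{\beta_k(\tau-t)}h$ thus gives the bounds on $h$ for all $k\ge k_0$, with $k_0$ fixed.

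For $k<k_0$, first replace $L_k(t)$ by $L_k$. If $k\ge2$, the semigroup $e^{t(L_k-\beta_k)}$ decays exponentially, and we apply Young's inequality to Duhamel's formula. If $k=1$, the solution is
$$
h(t)=ae^{\lambda(t-\tau)}h_*+\int_0^te^{(t-s)L_1}(1-P)S(s)\,ds-\int_t^\tau e^{(t-s)L_1}PS(s)\,ds .
$$
After multiplication by $e^{-\beta(t-s)}$ both kernels decay exponentially in $|t-s|$, and $\Re\lambda>\beta$. Young's inequality applies again. By \eqref{kappa}, the term $(L_k(t)-L_k)h$ is then absorbed in the source by a Neumann series. This also gives the last claim. The bound on $h_t$ follows from the equation.
\end{proof}

\subsection{Coordinates carried by the flow}\label{coord}

The unknowns are three real functions $h,\chi,q$ of $(t,x,Y)$, with $h=\chi=0$ on $Y=0$. From now on $V$ is evaluated at $(t,Y)$, and $\nabla,\dv,\Delta$ refer to $(x,Y)$. Put
$$
\Phi(t,x,Y)=(t,x,Y+h),\qquad J=1+h_Y,\qquad A=\begin{pmatrix}J&-h_x\\-h_x&(1+h_x^2)/J\end{pmatrix},
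$$
and define the velocity $u$ by
\begin{equation}\label{v}
u\circ\Phi=(V+v_1,v_2),\qquad v_1=\frac{\chi_Y+V'h}{J},\qquad v_2=-\chi_x+h_xv_1 .
\end{equation}
We shall solve the system
\begin{gather}
h_t+Vh_x+\chi_x=0,\label{S1}\\
\Delta\chi+\dv F=q-V''h,\qquad(\chi_Y+F_2)_{|Y=0}=0,\label{S2}\\
q_t+Vq_x-\eps\Delta q=f+\eps\dv G,\label{S3}
\end{gather}
in which
\begin{equation}\label{sources}
\begin{aligned}
F&=(-h_xv_1-h_Yv_2,\ h_xv_2-h_Yv_1),\qquad f=-\partial_x(v_1q)-\eps V'''h_Y,\\
G&=A\nabla(q/J)-\nabla q+V''B,\qquad B=\big(-h_x,\ (1+h_x^2)/J-1\big).
\end{aligned}
\end{equation}

Let us check that this system encodes the Navier-Stokes equations. In this paragraph we write $u$ for $u\circ\Phi$, and likewise for the vorticity $\omega=\partial_yu_1-\partial_xu_2$. With $\psi=\int_0^YV+Vh+\chi$, definition \eqref{v} gives
$$
Ju_1=\psi_Y,\qquad u_2-h_xu_1=-\psi_x .
$$
So $\psi\circ\Phi^{-1}$ is a stream function, and the flow is divergence free. Next,
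$$
v_1+h_xv_2=\chi_Y+V'h+F_2,\qquad-Jv_2=\chi_x+F_1 .
$$
Hence \eqref{S2} says that $u=0$ on the wall, and that
\begin{equation}\label{vort}
J\omega=\partial_Y(u_1+h_xu_2)-\partial_x(Ju_2)=JV'+q .
\end{equation}
Equation \eqref{S1} reads $h_t=-\psi_x=u_2-h_xu_1$. It says that the curves $Y=\text{const}$ are material, and it implies $J_t+\partial_x(Ju_1)=0$. The vorticity equation therefore becomes
\begin{equation}\label{vorteq}
\partial_t(J\omega)+\partial_x(Ju_1\omega)=\eps\dv(A\nabla\omega).
\end{equation}
Inserting \eqref{vort} and using $\partial_tV'=\eps V'''$, we obtain exactly \eqref{S3}.

\subsection{Function spaces}

We denote by $\hat f_k$ the Fourier coefficients in $x$. At the frequency $k$, $\nabla$ stands for $(ik,\partial_Y)$. The damping rate and the sublayer thickness at this frequency are
$$
\Lambda_k=\br k+\eps\br k^2,\qquad\delta_k=(\eps/\Lambda_k)^{1/2}.
$$
Note that $\delta_0\approx\eps^{1/2}$ and $\br k\delta_k\le1$. Also, $\delta_k$ decreases and $\br k\delta_k$ increases with $|k|$.

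Velocities and slopes are measured by
\begin{align*}
\|f\|_{X_k}&=\|f\|_{L^\infty}+\br k^{1/2}\|f\|_{L^2}+\delta_k^{1/2}\|f_Y\|_{L^2},\\
M_k(f)&=|f|_{\infty,X_k}+\Lambda_k^{1/2}|f|_{2,X_k}+(\br k/\Lambda_k)^{1/2}|f_t|_2 .
\end{align*}
Splitting $(0,\tau)$ at $t=1$, we deduce from \eqref{V} that
\begin{equation}\label{V3}
|V'''f|_2\lesssim\eps^{-1/4}M_k(f),\qquad\text{and hence}\qquad M_k(V'f)\lesssim M_k(f).
\end{equation}

The vorticity $q$ at the frequency $k$ is a superposition of layers of thicknesses $\delta_0,\dots,\delta_{|k|}$. We introduce the weights and the energy
$$
w_m(Y)=\delta_m^{1/2}+\delta_m^{-1/2}\min(Y,1),
$$
$$
E_k(q;w)=|wq|_\infty+\Lambda_k^{1/2}|wq|_2+\eps^{1/2}|w\nabla q|_2 ,
$$
and we set
$$
Q_k(q)=\inf\sum_{m=0}^{|k|}E_k(q^m;w_m),\qquad S_k(f)=\inf\sum_{m=0}^{|k|}|w_mf^m|_2 .
$$
The infima are over all decompositions $q=\sum q^m$ and $f=\sum f^m$.

For $k\neq0$, let $H_k^{-1}$ be the dual of $H_0^1(\RR_+)$ normed by $\|\nabla\zeta\|_{L^2}$. For $0\le m\le|k|$ we have
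\begin{gather}
\delta_k^{1/2}\|f\|_{L^2}+\sup_{Y'}\int_0^\infty e^{-|Y-Y'|}|f|\,dY\lesssim\|w_mf\|_{L^2},\label{w1}\\
\|f\|_{H_k^{-1}}\lesssim\min(\delta_0^{1/2},|k|^{-1/2})\,\|w_mf\|_{L^2}.\label{w2}
\end{gather}
Indeed, \eqref{w1} follows from $w_m\ge\delta_k^{1/2}$, from $\int_0^1w_m^{-2}\le1$, and from $w_m\ge1$ on $Y\ge1$. The bound \eqref{w2} follows from Hardy's inequality, since $\min(Y,|k|^{-1})\le\min(\delta_m^{1/2},|k|^{-1/2})\,w_m$.

Finally we sum over $k\in\ZZ$:
\begin{align*}
\|f\|_\cM&=\sum\br kM_k(\hat f_k),&\|q\|_\cQ&=\sum\br kQ_k(\hat q_k),\\
\|f\|_\cF&=\sum\br k\Lambda_k^{-1/2}S_k(\hat f_k),&\|G\|_\cG&=\eps^{1/2}\sum\br kS_k(\hat G_k).
\end{align*}
Clearly $\|\nabla q\|_\cG\le\|q\|_\cQ$. Functions in these spaces are analytic in $x$, with radius $\beta(\tau-t)/2$.

\begin{lemma}\label{prod}
We have $\|bb'\|_\cM\lesssim\|b\|_\cM\|b'\|_\cM$, $\|bG\|_\cG\lesssim\|b\|_\cM\|G\|_\cG$, and
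$$
\|q\nabla b\|_\cG+\|\partial_x(bq)\|_\cF\lesssim\|b\|_\cM\|q\|_\cQ .
$$
\end{lemma}

\begin{proof}
Consider two factors of frequencies $j$ and $l$. Let $k=j+l$ and $\rho=2\max(\br j,\br l)/\br k\ge1$. Since $\br k\rho\le2\br j\br l$, it suffices to estimate their product with a loss $C\rho^{1/2}$. The time weights cause no loss, because $\beta_k\le\beta_j+\beta_l$. For $i\in\{j,l\}$ we have
$$
\delta_k\le\rho\,\delta_i,\qquad\br k/\Lambda_k\le\rho\,\br i/\Lambda_i,\qquad\Lambda_k\lesssim\max(\Lambda_j,\Lambda_l).
$$

Placing the $L^2$ norm on the factor of higher frequency, we get $\|bb'\|_{X_k}\lesssim\rho^{1/2}\|b\|_{X_j}\|b'\|_{X_l}$. We place the $L^2_t$ norm on that factor as well. In $\partial_t(bb')$, we bound the undifferentiated factor in $L^\infty_{t,Y}$. This proves the first estimate.

For the others, let $b$ have frequency $l$. Consider one piece of $G$ or $q$ at the frequency $j$, with weight $w=w_m$, $m\le|j|$. If $m\le|k|$, we keep this weight for the product. If $m>|k|$, we use
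$$
w_{|k|}\le(\delta_k/\delta_m)^{1/2}w_m\le\rho^{1/2}w_m .
$$
It is thus enough to bound the products with the weight $w$. For $bG$ this is immediate. Placing $L^2_t$ on the factor of higher frequency, we have
$$
|k|\Lambda_k^{-1/2}|wbq|_2\le|k|\Lambda_k^{-1/2}\max(\Lambda_j,\Lambda_l)^{-1/2}M_l(b)E_j(q;w)\lesssim M_l(b)E_j(q;w).
$$
Lastly, $|w'|\le w/\delta_j$, so that
$$
\|wq\|_{L^\infty}^2\le2\|wq\|_{L^2}\big(\|wq_Y\|_{L^2}+\delta_j^{-1}\|wq\|_{L^2}\big).
$$
Hence $|wq|_{4,L^\infty}\lesssim\eps^{-1/4}E_j(q;w)$. On the other hand,
$$
|\nabla b|_4\lesssim\delta_l^{-1/2}|b|_{4,X_l}\lesssim\delta_l^{-1/2}\Lambda_l^{-1/4}M_l(b)=\eps^{-1/4}M_l(b).
$$
Therefore $\eps^{1/2}|wq\nabla b|_2\lesssim M_l(b)E_j(q;w)$.
\end{proof}

\section{Sublayer behavior}

In this section $F,f,G$ are given, and we solve the linear system \eqref{S1}--\eqref{S3} one frequency at a time. We drop the hats and write $\Lambda=\Lambda_k$. Negative frequencies are obtained by conjugation. Set
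$$
D_k(f,G)=\Lambda^{-1/2}S_k(f)+\eps^{1/2}S_k(G).
$$

\subsection{The sublayer equation}

We first solve
\begin{equation}\label{heat}
q_t+ikVq-\eps(\partial_Y^2-k^2)q=f+\eps\dv G
\end{equation}
with the natural boundary condition. That is, for all $\zeta\in H^1(\RR_+)$,
\begin{equation}\label{weak}
\frac d{dt}\br{q,\zeta}+ik\br{Vq,\zeta}+\eps\br{\nabla q+G,\nabla\zeta}=\br{f,\zeta},\qquad q_{|t=0}=0 .
\end{equation}

\begin{lemma}\label{neumann}
For $k\ge0$, the solution of \eqref{weak} satisfies $Q_k(q)\lesssim D_k(f,G)$.
\end{lemma}

\begin{proof}
Existence and uniqueness are standard. By linearity we may assume that $f$ and $G$ consist of one piece, with weight $w=w_m$. Let $D=\Lambda^{-1/2}|wf|_2+\eps^{1/2}|wG|_2$. The time weight adds a damping $\beta_k$ to the equation, and $\beta_k+\eps k^2\approx\Lambda$. The transport term is skew-symmetric.

The test function $\delta_mq$ thus gives $E_k(q;\delta_m^{1/2})\lesssim D$. With the test function $w^2q$, the only new term is
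$$
2\eps\int w|w'||q|(|q_Y|+|G|)\le\frac\eps4\|wq_Y\|^2+\eps\|wG\|^2+C\eps\delta_m^{-1}\|q\|^2 .
$$
Since $\eps\delta_m^{-1}\le\Lambda\delta_m$, the first estimate controls the last term. Hence $E_k(q;w)\lesssim D$.
\end{proof}

For $k\ge1$, the no-slip condition will prescribe the moment of $q$ against $e_k=e^{-kY}$. For a scalar function $g(t)$, let
$$
[g]=\Lambda^{1/2}|g|_2+\Lambda^{-1/2}|g_t|_2 .
$$
Since $\tau\ge1$, we have $|g|_\infty\lesssim[g]$. Let $\Theta_k=(k+\delta_k^{-1})e^{-Y/\delta_k}$, so that $\int\Theta_ke_k=1$.

\begin{lemma}\label{layer}
For $k\ge1$, there is a linear map $(f,G,g)\mapsto q$ such that $q$ solves \eqref{heat} in $Y>0$ and
$$
\int_0^\infty qe_k\,dY=g,\qquad q_{|t=0}=g(0)\Theta_k,\qquad Q_k(q)\lesssim D_k(f,G)+[g].
$$
\end{lemma}

\begin{proof}
Let $w=w_k$. We have $\|w\,\partial_Y^i\Theta_k\|_{L^2}\lesssim\delta_k^{-i}$ and $\eps\delta_k^{-2}=\Lambda$. Thus $E_k(g\Theta_k;w)\lesssim[g]$, and the left side of \eqref{heat} applied to $g\Theta_k$ is a source with $D_k\lesssim[g]$. Subtracting $g\Theta_k$, we may assume that $g=0$.

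Let $q^\flat$ solve \eqref{weak}, and let $\gamma=-\int q^\flat e_k$. Then $\gamma(0)=0$. We use \eqref{w1}, the equation \eqref{weak} with $\zeta=e_k$, and the inequalities $k\le\Lambda$ and $\eps k\le(\eps\Lambda)^{1/2}$. They give $[\gamma]\lesssim D_k(f,G)$.

We correct the moment by a Stokes layer. Extend $e^{\beta_k(\tau-t)}\gamma$ by reflection to $(0,2\tau)$, and then by zero. Let $\gamma^\sharp(\xi)$ be the Fourier transform in time of this extension. Then
$$
\int(\Lambda+|\xi|)^2\Lambda^{-1}|\gamma^\sharp|^2\,d\xi\lesssim[\gamma]^2 .
$$
Define $p$ by requiring that the Fourier transform of $e^{\beta_k(\tau-t)}p$ be
$$
p^\sharp=(\mu+k)\gamma^\sharp e^{-\mu Y},\qquad\eps\mu^2=i\xi+\beta_k+\eps k^2,\qquad\Re\mu>0 .
$$
Then $p_t=\eps(\partial_Y^2-k^2)p$ and $\int pe_k=\gamma$ on $(0,\tau)$. By the Paley-Wiener theorem, $p$ vanishes for $t<0$. We have $\Re\mu\approx|\mu|\gtrsim k$ and $\delta_k|\mu|\approx(1+|\xi|/\Lambda)^{1/2}$. Consequently
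\begin{gather*}
\|wp^\sharp\|^2\lesssim(1+|\xi|/\Lambda)^{1/2}|\gamma^\sharp|^2,\qquad\|wYp^\sharp\|\lesssim\delta_k|\gamma^\sharp|,\\
\eps\|w\nabla p^\sharp\|^2\lesssim(\Lambda+|\xi|)(1+|\xi|/\Lambda)^{1/2}|\gamma^\sharp|^2 .
\end{gather*}
Plancherel's theorem bounds the last two terms of $E_k(p;w)$ by $C[\gamma]$. For the first term, the Cauchy-Schwarz inequality gives
$$
\int\|wp^\sharp\|\,d\xi\lesssim\Big(\int\Lambda^{1/2}(\Lambda+|\xi|)^{-3/2}d\xi\Big)^{1/2}[\gamma]\lesssim[\gamma].
$$
In particular $p$ is continuous in time, and $p_{|t=0}=0$.

The sum $q^\flat+p$ has zero moment and zero initial value. It solves \eqref{heat} with $f$ replaced by $f+ikVp$. Since $|V|\lesssim Y$,
$$
D_k(ikVp,0)\lesssim k\Lambda^{-1}\delta_k[\gamma]\lesssim\delta_0D_k(f,G).
$$
For small $\eps$, a Neumann series removes this error.
\end{proof}

\subsection{Link between the sublayer and the displacement}

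Let $\mathcal X$ be the Banach space of real triples $X=(h,\chi,q)$ with $\hat h_0=0$ and $h=\chi=0$ on $Y=0$, normed by
$$
\|X\|=\|\nabla h\|_\cM+\|\nabla\chi\|_\cM+\|q\|_\cQ .
$$
Note that $\|h\|_\cM\le\|X\|$.

\begin{proposition}\label{linear}
Let $F\in\cM$, $f\in\cF$ and $G\in\cG$ be real, with $\hat f_0=0$. The system \eqref{S1}--\eqref{S3}, with the conditions \eqref{time} on $\hat h_k$, has a solution $X\in\mathcal X$ which depends linearly on $(a,F,f,G)$ and satisfies
$$
\|X\|\lesssim a+\|F\|_\cM+\|f\|_\cF+\|G\|_\cG .
$$
At $t=0$ we have $\hat q_0=0$, $\partial_Y\hat\chi_0=-(\widehat{F_2})_0$, and $\hat q_k=g_k\Theta_k$ for $k\ge1$, where $e^{\beta_k\tau}|g_k|$ obeys the same bound as $\|X\|$.
\end{proposition}

\begin{proof}
Let $K=a_k+M_k(F)+D_k(f,G)$. We must show that $M_k(\nabla h)+M_k(\nabla\chi)+Q_k(q)\lesssim K$ at each frequency.

Let first $k\ge1$. We argue by a fixed point on $q$. Given $q$, with $N=Q_k(q)<\infty$, set
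$$
\chi^\flat=\Delta_k^{-1}(q-\dv F).
$$
Let $h$ be given by Lemma \ref{dich} with $S=-ik\chi^\flat$, and set $\chi=\chi^\flat-\Delta_k^{-1}(V''h)$. Then \eqref{S1} and the differential equation in \eqref{S2} hold.

\emph{Step 1: the sublayer barely moves the material curves.} By \eqref{w2},
\begin{equation}\label{flat}
|\nabla\chi^\flat|_\infty+\Lambda^{1/2}|\nabla\chi^\flat|_2\lesssim\delta_0^{1/2}N+M_k(F).
\end{equation}
Since $\Lambda_1\approx1$, Lemma \ref{dich} gives
\begin{equation}\label{hweak}
\Lambda^{1/2}\big(|h|_\infty+|h|_2+|h_t|_2\big)\lesssim\delta_0^{1/2}N+K .
\end{equation}

\emph{Step 2: bounds on $\nabla\chi$.} The Green function of $\Delta_k$ has a gradient bounded by $Ce^{-k|Y-Y'|}$. Also $\|\partial_Y\nabla\Delta_k^{-1}q\|_{L^2}\lesssim\|q\|_{L^2}$. With \eqref{w1} and \eqref{w2}, this yields
$$
\|\nabla\Delta_k^{-1}q\|_{X_k}\lesssim\|w_mq\|_{L^2}\quad(0\le m\le k),\qquad\|\nabla\Delta_k^{-1}(V''h)\|_{X_k}\lesssim\|h\|_{L^2}.
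$$
If $\phi=-\Delta_k^{-1}\dv F$, then $\|\nabla\phi\|_{L^2}\le\|F\|_{L^2}$ and $\partial_Y(\phi_Y+F_2)=k^2\phi-ikF_1$. So $k\phi$ and $\phi_Y+F_2$ are bounded in $X_k$ by $Ck^{1/2}\|F\|_{L^2}$. Altogether,
\begin{equation}\label{chi}
|\nabla\chi|_{\infty,X_k}+\Lambda^{1/2}|\nabla\chi|_{2,X_k}\lesssim N+K .
\end{equation}

\emph{Step 3: bounds on $\nabla h$.} We have
$$
(\partial_t+ikV)h=-ik\chi,\qquad(\partial_t+ikV)h_Y=-ik(\chi_Y+V'h).
$$
The first equation shows that $h$ vanishes on $Y=0$. Multiplication by $\exp(-ik\int_s^tV)$ has norm $O(1+k(t-s))$ on $X_k$. The kernel $k(1+kt)e^{-\beta_kt}$ has norm $O(1)$ in $L^1(\RR_+)$ and $O(k^{1/2})$ in $L^2(\RR_+)$. The initial value is zero unless $k=1$. In that case it lies in the range of $P$, so that $\|h(0)\|_{H^2}\lesssim e^{-\beta\tau}|h|_\infty$.

We apply Duhamel's formula and Young's inequality, first to $kh$ and then to $h_Y$. We find that $\nabla h$ satisfies \eqref{chi}. The equations also give $|\nabla h_t|_2\lesssim k(|\nabla h|_2+|\nabla\chi|_2)$. Hence
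\begin{equation}\label{hstrong}
M_k(\nabla h)\lesssim N+K .
\end{equation}

\emph{Step 4: the no-slip condition.} Integrating the equation in \eqref{S2} against $e_k$, we get
$$
(\chi_Y+F_2)_{|Y=0}=g-\int qe_k\,dY,\qquad g:=\int(V''h+ikF_1+kF_2)e_k\,dY .
$$
Since $\|ke_k\|_{L^2}\le k^{1/2}$, the contribution of $F$ to $[g]$ is $O(M_k(F))$. For the other term we use
\begin{equation}\label{dt}
\partial_t(V''h)=V''h_t+\eps\partial_Y(V'''h)-\eps V'''h_Y,
\end{equation}
and we integrate by parts, with no boundary term. By \eqref{V3}, \eqref{hweak} and \eqref{hstrong},
$$
[g]\lesssim\delta_0^{1/2}N+K+\eps^{3/4}(N+K)\lesssim\delta_0^{1/2}N+K .
$$
Let $q^{\rm new}$ be given by Lemma \ref{layer} with the data $(f,G,g)$. The map $q\mapsto q^{\rm new}$ is affine, and its linear part has norm $O(\delta_0^{1/2})$ for $Q_k$. It therefore has a unique fixed point. This solves the system, with $N+[g]\lesssim K$. We set $g_k=g(0)$.

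\emph{Step 5: the time derivative of $\nabla\chi$.} From \eqref{heat}, \eqref{w1} and \eqref{w2},
$$
|q_t|_{2,H_k^{-1}}\lesssim k^{-1/2}\big(kS_k(q)+S_k(f)\big)+\eps\delta_k^{-1/2}\big(S_k(\nabla q)+S_k(G)\big)\lesssim(\Lambda/k)^{1/2}K .
$$
Here we used $\eps^{1/2}\delta_k^{-1/2}=(\Lambda\delta_k)^{1/2}\le(\Lambda/k)^{1/2}$. We differentiate \eqref{S2} in time and use \eqref{dt}. This gives
$$
|\nabla\chi_t|_2\lesssim|q_t|_{2,H_k^{-1}}+|h_t|_2+\eps|V'''\nabla h|_2+|F_t|_2\lesssim(\Lambda/k)^{1/2}K .
$$
Together with \eqref{chi}, this proves $M_k(\nabla\chi)\lesssim K$.

\emph{Step 6: the frequency $k=0$.} We take $h=0$, and we let $q$ solve \eqref{weak}, where $f=0$. Put
$$
\bar v=\eps\int_0^t(q_Y+G_2)\,ds .
$$
By \eqref{weak}, $\br{q,\zeta}=-\br{\bar v,\zeta_Y}$ for all $\zeta\in H^1$. Thus $\bar v_Y=q$, and $\bar v=0$ on $Y=0$. So $\chi=\int_0^Y(\bar v-F_2)$ solves \eqref{S2}. By Lemma \ref{neumann} and $\beta_0>0$,
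$$
|\bar v|_\infty+|\bar v|_2\lesssim|\bar v_t|_2\lesssim\delta_0^{1/2}K,\qquad|\bar v_Y|_\infty+|\bar v_Y|_2\lesssim\delta_0^{-1/2}K .
$$
Since $\|\bar v\|_{L^\infty}^2\le2\|\bar v\|_{L^2}\|\bar v_Y\|_{L^2}$, we conclude that $M_0(\bar v)\lesssim K$.
\end{proof}

\section{Instability of the Prandtl layer}

\subsection{An exact solution}

Let $X\in\mathcal X$ be small, and let $v,F,f,G$ be defined by \eqref{v} and \eqref{sources}. By Lemma \ref{prod} and \eqref{V3}, the functions
$$
J^{-1}-1=\sum_{i\ge1}(-h_Y)^i,\qquad v,\qquad A-I,\qquad B
$$
are $O(\|X\|)$ in $\cM$. We write
$$
G=(A/J-I)\nabla q+A\big(q\nabla J^{-1}\big)+V''B .
$$
Lemma \ref{prod} bounds $F$, $\partial_x(v_1q)$ and the first two terms of $G$ by $C\|X\|^2$. For the remaining two terms we use the single weight $w_0\le2\delta_0^{-1/2}$. With \eqref{V3}, this gives
$$
\|V''B\|_\cG\lesssim\eps^{1/4}\|X\|,\qquad\|\eps V'''h_Y\|_\cF\lesssim\eps^{1/2}\|X\| .
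$$
Hence
\begin{equation}\label{nonlin}
\|F\|_\cM\lesssim\|X\|^2,\qquad\|f\|_\cF+\|G\|_\cG\lesssim\|X\|^2+\eps^{1/4}\|X\| .
\end{equation}
All these expressions are convergent sums of multilinear terms. The same bounds therefore show that $X\mapsto(F,f,G)$ has Lipschitz constant $O(\varrho+\eps^{1/4})$ on a small ball of radius $\varrho$. Moreover $\hat f_0=0$, because $\hat h_0=0$.

We compose this map with the solution operator of Proposition \ref{linear}. For $a$ and $\eps$ below thresholds independent of $\tau$, we obtain a contraction of a ball of radius $Ca$. Its fixed point solves \eqref{S1}--\eqref{sources} and \eqref{time}, with
\begin{equation}\label{Xa}
\|X\|\lesssim a .
\end{equation}

\subsection{Back to the Navier-Stokes equations}

By \eqref{Xa} and \eqref{S1}, the functions $h$, $\nabla h$ and $h_t$ are $O(a)$ in $L^\infty$. So $\Phi$ is a bi-Lipschitz map of the space-time domain onto itself. The perturbation $\tilde u=u-(V(t,y),0)$ is given by
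\begin{equation}\label{utilde}
\tilde u\circ\Phi=\big(v_1+V(t,Y)-V(t,Y+h),\ v_2\big).
\end{equation}
For fixed $\eps$, it belongs to $C_tL^2\cap L^\infty_tH^1_0$. By Lemma \ref{prod}, $\nabla(q/J)\in L^2_tL^2$, so the vorticity is locally in $L^2_tH^1$.

With this regularity, the identities of Section \ref{coord} hold in the sense of distributions. The weak form of \eqref{vorteq} is carried by $\Phi$ to the weak form of the vorticity equation, with Lipschitz test functions. Hence
$$
\mathcal R=\partial_t\tilde u+V\partial_x\tilde u+(\tilde u_2V',0)+\dv(\tilde u\otimes\tilde u)-\eps\Delta\tilde u,
$$
computed in the variables $(x,y)$, is curl free. In particular the $x$-average of $\mathcal R_1$ does not depend on $y$. When tested against a function of time, this average belongs to $H^{-1}(\RR_+)$, so it vanishes. Thus $\mathcal R$ is the gradient of a periodic pressure.

It follows that $u$ solves the Navier-Stokes equations with no force and with the no-slip condition, and that $\tilde u$ is in the energy class. In two dimensions such a solution is determined by its initial value, and it is smooth for $t>0$ \cite{Tem}. By \eqref{Xa} and \eqref{utilde},
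\begin{equation}\label{up}
\|\tilde u(t)\|_{L^\infty}\lesssim ae^{-\beta(\tau-t)/2}.
\end{equation}

\subsection{Size at the final time}

At the frequency $k=1$, the bounds \eqref{flat}, \eqref{nonlin} and \eqref{Xa} give
$$
|\chi^\flat|_\infty+|\chi^\flat|_2\lesssim a(\eps^{1/4}+a).
$$
Lemma \ref{dich} then yields $\|\hat h_1(\tau)-ah_*\|_{L^2}\lesssim a(\kappa+\eps^{1/4}+a)$. Recall that $\hat\chi_1=\chi^\flat-\Delta_1^{-1}(V''\hat h_1)$ and $v_2=-\chi_x+h_xv_1$. Using \eqref{kappa}, we get
$$
\big\|(\widehat{v_2})_1(\tau)+ia\chi_*\big\|_{L^2}\lesssim a(\kappa+\eps^{1/4}+a).
$$
Fix $R_0$ such that $\chi_*$ does not vanish identically on $(0,R_0)$. We now fix $a>0$, $t_0$ and $\nu_0$ so small that
$$
\int_0^{R_0}\!\!\int_0^{2\pi}|v_2(\tau)|\,dx\,dY\ge2\pi\big\|(\widehat{v_2})_1(\tau)\big\|_{L^1(0,R_0)}\ge\pi a\|\chi_*\|_{L^1(0,R_0)} .
$$
Since $J\ge1/2$ and $|h|\le1$, the integral of $|u_2(\tau)|$ over $(0,2\pi)\times(0,R_0+1)$ is bounded below by a positive constant.

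In the original variables, $\TT$ contains $n$ periods, and $n\ell^2\approx\sqrt\nu$. This proves \eqref{large} for $p=1$ and a suitable $R$. The other values of $p$ follow from H\"older's inequality.

\subsection{Size at the initial time}

In this subsection all functions are taken at $t=0$, and constants may depend on $s$. The function $h$ has only the frequencies $\pm1$, and $\hat h_1$ lies in the range of $P$. Hence $\|h\|_{H^s}\lesssim e^{-\beta\tau}$. In particular $\Phi$ is smooth, with derivatives bounded uniformly in $\eps$ and $\tau$.

Next, $\hat q_0=0$ and $\hat q_k=g_k\Theta_k$, with $|g_k|\lesssim e^{-\beta_k\tau}$ and $\delta_k^{-1}\lesssim k\eps^{-1/2}$. Since $\tau\ge1$, summation over $k\ge1$ gives
$$
\|q\|_{H^{s-1}}\lesssim\eps^{-s/2}e^{-\beta\tau},\qquad s\ge1 .
$$
By \eqref{vort}, the vorticity of $\tilde u$ is $(V'(Y)-V'(Y+h)+q/J)\circ\Phi^{-1}$. It obeys the same bound, because all derivatives of $V(0,\cdot)$ are bounded.

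The nonzero frequencies of $\nabla\chi$ are $O(e^{-\beta\tau})$ in $L^2$ by \eqref{Xa}. So is the zero frequency, since it equals $-(\widehat{F_2})_0$ and $\|F\|_{L^2}\lesssim\|\nabla h\|_{L^2}\|v\|_{L^\infty}$. Thus $\|\tilde u\|_{L^2}\lesssim e^{-\beta\tau}$. As $\tilde u$ is divergence free and vanishes on the wall,
$$
\|\tilde u\|_{H^s}\lesssim\|\tilde u\|_{L^2}+\|\curl\tilde u\|_{H^{s-1}}\lesssim\eps^{-s/2}e^{-\beta\tau}.
$$

In the original variables each derivative costs a further factor $\ell^{-1}\approx\nu^{-1/2}$. Moreover $\beta/\ell=\alpha_0\beta/(\theta\sqrt\nu)\ge r/\sqrt\nu$ for small $\nu$. This gives \eqref{small}, and \eqref{up} gives \eqref{upper}. Theorem \ref{main} is proved.

\section{Non-monotonic profiles}

\subsection{Long wave instability}

We prove Theorem \ref{nonmon}. The substitution $\psi=(U-c)h$ turns \eqref{Ray} into
\begin{equation}\label{disp}
h'=(U-c)^{-2}p,\qquad p'=\alpha^2(U-c)^2h,\qquad h(0)=0,\quad h\in H^1(\RR_+).
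\end{equation}
By Sard's theorem, there are regular values $c_-<U(z_0)<c_+$ of $U$ such that $U_\infty\notin[c_-,c_+]$. Choose $Z$ so that $U$ stays at a positive distance from $[c_-,c_+]$ on $[Z,\infty)$. For $c=\xi+i\eta$ with $\eta>0$, set
$$
m(c)=\int_0^Z\frac{dz}{U-c},\qquad I(c)=\int_0^Z\frac{dz}{|U-c|^2}=\frac{\Im m(c)}\eta .
$$
Note that $|m'(c)|\le I(c)$.

\emph{Step 1: points where $m'$ is large and negative.} Since $|U-U(z_0)|\le C|z-z_0|^2$, we have $\Im m(U(z_0)+i\eta)\gtrsim\eta^{-1/2}$ for small $\eta$. On the other hand, $\Im m(c_\pm+i\eta)$ stays bounded, because $c_\pm$ are regular values.

Let $c_n=\xi_n+i\eta_n$ maximize $\eta^{1/4}\Im m(\xi+i\eta)$ over $[c_-,c_+]\times[1/n,1]$. The maximum tends to infinity. Hence $\eta_n\to0$, $I_n:=I(c_n)\to\infty$, and $c_-<\xi_n<c_+$ for large $n$. At $c_n$ we therefore have
$$
\partial_\xi\Im m=0,\qquad\partial_\eta(\eta^{1/4}\Im m)\le0 .
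$$
By the Cauchy-Riemann equations, $m'(c_n)$ is real and $m'(c_n)\le-I_n/4$.

For $\Im\zeta>-1$ we have
$$
|U-c_n|\le\Big(1+\frac{|\zeta|}{1+\Im\zeta}\Big)|U-c_n-\eta_n\zeta| .
$$
Thus $I(c_n+\eta_n\zeta)=O(I_n)$, locally uniformly in $\zeta$. Along a subsequence, $\xi_n\to\xi_*$, and $m'(c_n+\eta_n\zeta)/I_n$ converges locally uniformly to a holomorphic function $\varphi(\zeta)$ with $\varphi(0)\in[-1,-1/4]$.

By maximality, $I(c_n+is\eta_n)\le(1+s)^{-5/4}I_n$ for fixed $s>0$ and large $n$. So $\varphi(is)\to0$ as $s\to\infty$, and $\varphi$ is not constant.

\emph{Step 2: the dispersion relation.} Let
$$
\alpha_n=\frac{-1}{\varphi(0)(U_\infty-\xi_*)^2I_n}>0,
$$
and take $\alpha=\alpha_n$ and $c=c_n+\eta_n\zeta$. On $[0,Z]$, we solve \eqref{disp} with $p(0)=1$. Since $\alpha_n^2I(c)=O(I_n^{-1})$, the integral equations give
$$
p(Z)=1+O(I_n^{-1}),\qquad h(Z)=m'(c)+O(1),
$$
locally uniformly in $\zeta$.

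On $[Z,\infty)$, put $s=\alpha(z-Z)$ and $b(s)=(U(Z+s/\alpha)-c)^2$. For large $n$, $\Re b$ is bounded below by a positive constant. By the Lax-Milgram lemma, the problem
$$
(bH')'=bH,\qquad H(0)=1,
$$
has a unique solution $H\in H^1(\RR_+)$, which is holomorphic in $c$. As $n\to\infty$, $b$ converges boundedly and pointwise on $s>0$ to $(U_\infty-\xi_*)^2$. Hence $H\to e^{-s}$ in $H^1$, and
$$
d:=-b(0)H'(0)=\int_0^\infty b\,(H'^2+H^2)\,ds\longrightarrow(U_\infty-\xi_*)^2,
$$
locally uniformly in $\zeta$.

The solution on $[0,Z]$ is continued by $h(Z)H$ precisely when
$$
p(Z)+\alpha_nd\,h(Z)=0 .
$$
The left side is holomorphic in $\zeta$, and it converges locally uniformly to $1-\varphi(\zeta)/\varphi(0)$. This limit vanishes at $\zeta=0$ but not identically. By Hurwitz's theorem, for large $n$ there is a root with $|\zeta|<1/2$. The corresponding $c$ has $\Im c>0$, so $U$ is spectrally unstable.

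\emph{Step 3: non-monotonic profiles.} Suppose that $U'$ does not vanish on the set $\{U\ne U_\infty\}$. On a component of this set which does not contain $0$, $U$ would tend to $U_\infty$ at both ends, and would have a critical point. So the set is either empty or an interval containing $0$, and $U$ is monotonic. This proves the last assertion of Theorem \ref{nonmon}.

\subsection{The three dimensional case}

We prove Corollary \ref{threeD}. We first find a unit vector $\mathbf n$ of rational direction such that $\mathbf n\cdot\mathbf U$ is spectrally unstable.

The set of $\mathbf n$ for which $\mathbf n\cdot\mathbf U$ is not monotonic is open. If it is not empty, it contains a rational direction, and Theorem \ref{nonmon} applies. If it is empty, take $\mathbf n$ orthogonal to $\mathbf U(\infty)$. Then $\mathbf n\cdot\mathbf U$ is monotonic and vanishes at both ends, so it is zero. Hence $\mathbf U=U\mathbf e$ with $U$ monotonic. Outside the excluded case $U$ is spectrally unstable, and any rational direction not orthogonal to $\mathbf e$ will do.

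Write $\mathbf n=\mathbf m/|\mathbf m|$ with $\mathbf m\in\ZZ^2$. We consider flows which depend only on $t$, $\mathbf n\cdot x$ and $y$, with period $L/|\mathbf m|$ in $\mathbf n\cdot x$. Their components along $\mathbf n$ and along the normal solve the two dimensional equations \eqref{NS}. For these we take the solution given by Theorem \ref{main}. The third component solves a linear transport-diffusion equation with the Dirichlet condition, and we leave its initial value unperturbed. The bounds \eqref{small} and \eqref{large} follow.

\begin{thebibliography}{99}

\bibitem{And} C. R. Anderson, Vorticity boundary conditions and boundary vorticity generation for two-dimensional viscous incompressible flows, J. Comput. Phys. 80 (1989).

\bibitem{BG} D. Bian and E. Grenier, Instability of shear layers and Prandtl's boundary layers, arXiv:2401.15679.

\bibitem{Br} Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, Nonlinearity 12 (1999).

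\bibitem{CKV} P. Constantin, I. Kukavica and V. Vicol, Contrast between Lagrangian and Eulerian analytic regularity properties of Euler equations, arXiv:1504.00727.

\bibitem{DH} P. G. Drazin and L. N. Howard, The instability to long waves of unbounded parallel inviscid flow, J. Fluid Mech. 14 (1962).

\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010).

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, Gevrey stability of Prandtl expansions for 2-dimensional Navier-Stokes flows, Duke Math. J. 167 (2018).

\bibitem{G} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).

\bibitem{GN1} E. Grenier and T. T. Nguyen, Sublayer of Prandtl boundary layers, arXiv:1705.04672.

\bibitem{GN2} E. Grenier and T. T. Nguyen, $L^\infty$ instability of Prandtl layers, Ann. PDE 5 (2019); arXiv:1803.11024.

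\bibitem{GN3} E. Grenier and T. T. Nguyen, On nonlinear instability of Prandtl's boundary layers: the case of Rayleigh's stable shear flows, arXiv:1706.01282.

\bibitem{LZ} Z. Lin and C. Zeng, Unstable manifolds of Euler equations, Comm. Pure Appl. Math. 66 (2013).

\bibitem{LWY} C.-J. Liu, Y.-G. Wang and T. Yang, On the ill-posedness of the Prandtl equations in three-dimensional space, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane, Comm. Pure Appl. Math. 67 (2014).

\bibitem{NN} T. T. Nguyen and T. T. Nguyen, The inviscid limit of Navier-Stokes equations for analytic data on the half-space, Arch. Ration. Mech. Anal. 230 (2018).

\bibitem{Pad} M. Paddick, Stability and instability of Navier boundary layers, arXiv:1103.5009.

\bibitem{QR} L. Quarisa and J. L. Rodrigo, Full instability of boundary layers with the Navier boundary condition, arXiv:2310.14999.

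\bibitem{SC} M. Sammartino and R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II, Comm. Math. Phys. 192 (1998).

\bibitem{Tem} R. Temam, Navier-Stokes Equations: Theory and Numerical Analysis, North-Holland, 1977.

\end{thebibliography}

\end{document}
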